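# A short proof of the Ardakov–Wadsley dimension bound, for all primes and modulo $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ardakov and Wadsley proved that an infinite-dimensional finitely generated module over the rational Iwasawa algebra of a split semisimple compact $p$-adic Lie group has canonical dimension at least half the minimal dimension of a non-zero coadjoint orbit, provided $p$ is very good. We prove this by counting linearly independent operators on finite-dimensional quotients of the module. The only tool beyond textbook facts is Lagrange interpolation. The proof works for every prime and gives the same bound in characteristic $p$.

## 1. Introduction

Let $G$ be a compact $p$-adic analytic group of dimension $n\ge 1$, with $\mathbb Q_p$-Lie algebra $\mathfrak g$. Let $K/\mathbb Q_p$ be a finite extension with ring of integers $R$ and uniformiser $\pi$, and let $k$ be a field of characteristic $p$. Consider the Noetherian rings
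$$KG=K\otimes_R R[[G]],\qquad kG=k[[G]].$$
The *grade* of a non-zero finitely generated module $M$ over a Noetherian ring $A$ is
$$j_A(M)=\min\{i:\operatorname{Ext}^i_A(M,A)\ne0\}.$$
For $A=KG$ or $kG$, the *canonical dimension* of $M$ is the integer $d(M)=n-j_A(M)$.

Suppose that $\mathfrak g$ is split semisimple. Let $G_{\mathbb C}$ be a complex semisimple group with the same root system, and let $r$ be half the smallest dimension of a non-zero coadjoint $G_{\mathbb C}$-orbit. Such orbits have positive even dimension, so $r$ is a positive integer.

**Theorem.** *Let $p$ be any prime, and let $\mathfrak g$ be split semisimple.*

*(a) Every finitely generated $KG$-module $M$ with $\dim_K M=\infty$ satisfies $d(M)\ge r$.*

*(b) Every finitely generated $kG$-module $N$ with $\dim_k N=\infty$ satisfies $d(N)\ge r$.*

### Previous results

For very good $p$, part (a) is the main theorem of Ardakov and Wadsley [AW, Theorem A]. It is an analogue of a theorem of Smith [Sm] on enveloping algebras. Their proof passes by microlocalisation to completed enveloping algebras. In that setting it establishes versions of Beilinson–Bernstein localisation, Bernstein's inequality and Quillen's lemma. It then uses the geometry of Springer fibres and nilpotent orbits in characteristic $p$.

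Schmidt [Sc] proved a locally analytic analogue. Ardakov and Johansson [AJ] removed the splitness hypothesis for odd very good $p$. Both papers reduce to the results of [AW], and I know of no earlier proof that avoids this machinery.

Less was known in characteristic $p$. Timmins [T] excluded canonical dimension one when $\mathfrak g$ is split semisimple over a finite extension $F\neq\mathbb Q_p$. He notes that his methods do not easily extend to dimension two or higher. Zhao [Z] determined the dimension for $\mathrm{GL}_2(F)$ and for quaternion units under a Casimir annihilation condition. Wadsley [W] proved a Bernstein-type inequality for Iwasawa algebras of Heisenberg groups.

### What is new

The main contribution is a short proof of [AW, Theorem A] that uses none of the results above. It also removes the restriction on $p$ and proves (b). To my knowledge both of these strengthenings are new. We do not reprove the auxiliary Theorems B–D of [AW], which are not needed here, or the non-split extension [AJ].

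Part (a) follows from (b) by reducing a lattice modulo $\pi$. For (b), we shrink $G$ and let $\mathfrak m$ be the augmentation ideal of $kG$. The space $V=N/\mathfrak m^{t+1}N$ has dimension $O(t^{d(N)})$. We show that a Heisenberg subgroup of dimension $2r-1$ supplies roughly $(t/\log t)^{2r-1}$ linearly independent operators on $V$. Hence $2d(N)\ge 2r-1$.

As explained in [AW, §1.2], Smith's proof does not carry over to Iwasawa algebras because canonical dimension behaves badly on passing to submodules over subalgebras. We avoid this problem by letting the subgroup act only on the finite-dimensional spaces $V$.

Two ideas are borrowed. The Heisenberg subalgebra attached to a long root is a classical source of lower bounds: see [J, Sm] for enveloping algebras, and [LS, BKMS] for finite groups. Comparing a space of operators with a full space of linear maps is the idea of Joseph's proof of Bernstein's inequality for Weyl algebras [C, Chapter 9].

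## 2. Standard background

The facts in this section predate [AW]. They apply to every compact $p$-adic analytic group, including $\mathbb Z_p^n$, and have nothing to do with semisimplicity.

**Fact 1 (open subgroups).** Restriction to an open subgroup $H\le G$ preserves finite generation and canonical dimension.

Indeed, $KG$ is free of finite rank over $KH$, and $KG\cong\operatorname{Hom}_{KH}(KG,KH)$. So Shapiro's lemma gives $\operatorname{Ext}^i_{KG}(M,KG)\cong\operatorname{Ext}^i_{KH}(M,KH)$. The same holds over $k$. See also [AB, Lemma 5.4].

**Fact 2 (Lazard; see [DDMS, Theorems 7.24, 9.8 and 9.10]).** Let $e_1,\dots,e_n$ be a basis of $\mathfrak g$. After multiplying the basis by a sufficiently high power of $p$, the following hold.

- The lattice $L=\bigoplus_i\mathbb Z_pe_i$ satisfies $[L,L]\subseteq p^2L$.
- The set $H=\exp L$ is an open uniform subgroup of $G$, with multiplication given by the Campbell–Hausdorff series.
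- The ring $kH$ is complete and separated for the powers of its augmentation ideal $\mathfrak m$, and its associated graded ring is a polynomial ring:
$$\operatorname{gr}kH=k[X_1,\dots,X_n],\qquad X_i=(\exp e_i-1)+\mathfrak m^2.$$

The last statement is given in [DDMS] for $k=\mathbb F_p$. The general case follows by extending scalars and completing.

**Fact 3 (Björk; see [LvO, Proposition II.2.2.1, Theorems III.2.2.5 and III.2.5.2]).** Let $A$ have a complete, separated, exhaustive $\mathbb Z$-filtration such that $\operatorname{gr}A$ is Noetherian and Auslander regular. Then $A$ is Noetherian and Auslander regular. Moreover, if $M\ne0$ is generated by a finite set $S$ and is filtered by $F_iM=\sum_{x\in S}(F_iA)x$, then
$$j_A(M)=j_{\operatorname{gr}A}(\operatorname{gr}M).$$

Auslander regularity is used only to apply this fact. It holds for fields and passes to polynomial rings [E, Theorem 4.2] and to central localisations.

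We need two familiar consequences, for $H$ as in Fact 2.

First, let $N\ne0$ be a finitely generated $kH$-module, and put $\operatorname{gr}N=\bigoplus_t\mathfrak m^tN/\mathfrak m^{t+1}N$. Over $k[X_1,\dots,X_n]$, grade equals codimension of support. By Fact 3, $d(N)$ is therefore the Krull dimension of $\operatorname{gr}N$. The Hilbert–Serre theorem gives
$$\dim_k N/\mathfrak m^{t+1}N=O\big(t^{d(N)}\big)\qquad(t\to\infty).\tag{1}$$

Second, let $M\neq 0$ be a finitely generated $KH$-module, let $M_0$ be the $R[[H]]$-span of a finite generating set, and take $k=R/\pi R$. The filtrations by $\pi^iR[[H]]$ and $\pi^iM_0$, for $i\in\mathbb Z$, have associated graded objects $kH[Y^{\pm1}]$ and $(M_0/\pi M_0)[Y^{\pm1}]$. Adjoining the central variable $Y^{\pm1}$ is a faithfully flat base change, so it does not alter the grade. Fact 3 gives
$$d(M)=d(M_0/\pi M_0),\tag{2}$$
where the right side is computed over $kH$.

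The definition of $d(M)$ in [AW] has the self-injective dimension of $KG$ in place of $n$. The two are known to be equal. For a lower bound we need only that the self-injective dimension is at least $n$. This follows from Fact 1 and (2), which give $j_{KG}(K)=n$ for the trivial module.

## 3. Heisenberg relations force large dimension

**Lemma 1.** *Let $V$ be a finite-dimensional vector space over a field $k$ of characteristic $p$, and let $m\ge0$ and $s\ge1$ be integers. Let $x_1,\dots,x_m,y_1,\dots,y_m,z\in\mathrm{GL}(V)$ satisfy $x_iy_i=zy_ix_i$, with all other pairs commuting. Suppose that $z$ is unipotent and*
$$(z-1)^{(2ms+1)p^s}\ne0.$$
*Then $(\dim V)^2\ge p^{(2m+1)s}$.*

*Proof.* Put $q=p^s$ and $I=\{0,\dots,q-1\}$. For $a\in I^{2m}$ let
$$w_a=x_1^{a_1}\cdots x_m^{a_m}\,y_1^{a_{m+1}}\cdots y_m^{a_{2m}}.$$
It suffices to show that the $q^{2m+1}$ operators $z^jw_a$, for $j\in I$ and $a\in I^{2m}$, are linearly independent in $\operatorname{End}_k(V)$. Suppose instead that
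$$\sum_a f_a(z)\,w_a=0,\tag{3}$$
where the $f_a\in k[T]$ have degree less than $q$ and $f_b\ne0$ for some $b\in I^{2m}$.

For $\phi\in\operatorname{End}_k(V)$ and $1\le i\le m$, put
$$\sigma_i(\phi)=y_i^{-1}\phi\,y_i,\qquad \sigma_{m+i}(\phi)=x_i\,\phi\,x_i^{-1}.$$
These maps commute with left multiplication by $z$, and $\sigma_i(w_a)=z^{a_i}w_a$ for $1\le i\le 2m$. So the interpolation operator
$$\prod_{i=1}^{2m}\ \prod_{j\in I\setminus\{b_i\}}(\sigma_i-z^j)$$
kills $w_a$ for every $a\ne b$. Apply it to (3) and cancel the invertible operator $w_b$. We obtain $P(z)=0$, where
$$P(T)=f_b(T)\prod_{i=1}^{2m}\ \prod_{j\in I\setminus\{b_i\}}(T^{b_i}-T^j).$$

We now bound the order of vanishing of $P$ at $T=1$. For $j\in I\setminus\{b_i\}$, write $|b_i-j|=p^\nu h$ with $p\nmid h$ and $0\le\nu<s$. Then
$$T^{b_i}-T^j=\pm\, T^{\min(b_i,j)}\,(T^h-1)^{p^\nu}$$
vanishes at $1$ to order exactly $p^\nu$. For given $i$ and $\nu$, there are at most $q/p^\nu$ such $j$. Thus each of the $2ms$ pairs $(i,\nu)$ contributes at most $q$ to the order. The factor $f_b$ contributes less than $q$.

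So $P$ vanishes at $1$ to order less than $(2ms+1)q$. The minimal polynomial of $z$ is a power of $T-1$ and divides $P$. Hence $(z-1)^{(2ms+1)q}=0$, a contradiction. ∎

## 4. A basis of Heisenberg elements

From now on $\mathfrak g$ is split semisimple and $m=r-1$. Call a non-zero element $e\in\mathfrak g$ a *Heisenberg element* if there are $u_1,\dots,u_m,v_1,\dots,v_m\in\mathfrak g$ such that
$$[u_i,v_j]=\delta_{ij}e,\qquad [u_i,u_j]=[v_i,v_j]=[e,u_i]=[e,v_i]=0\quad\text{for all } i,j.\tag{4}$$
This property is preserved by automorphisms of $\mathfrak g$. It is also preserved by non-zero scalar multiples, since we can rescale the $u_i$.

**Lemma 2.** *The Heisenberg elements span $\mathfrak g$.*

*Proof.* Fix a root space decomposition of $\mathfrak g$. Let $\theta$ be a long root of any one simple ideal, let $h$ be its coroot, and let $0\ne e\in\mathfrak g_\theta$. We first show that $e$ is a Heisenberg element.

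We have $\theta(h)=2$. Since $\theta$ is long, $\alpha(h)\in\{-1,0,1\}$ for every root $\alpha\ne\pm\theta$. Let $\Psi$ be the set of roots with $\alpha(h)=1$. The map $\alpha\mapsto-s_\theta(\alpha)=\theta-\alpha$ is an involution of $\Psi$. It has no fixed point, because $\theta/2$ is not a root. So $|\Psi|=2l$ for some $l\geq 0$, and
$$\Psi=\{\alpha_1,\ \theta-\alpha_1,\ \dots,\ \alpha_l,\ \theta-\alpha_l\}.$$
For $\alpha,\beta\in\Psi\cup\{\theta\}$ we have $(\alpha+\beta)(h)\ge2$. Hence $[\mathfrak g_\alpha,\mathfrak g_\beta]$ is zero unless $\alpha+\beta=\theta$, in which case it is $\mathfrak g_\theta$. Suitably scaled vectors $u_i\in\mathfrak g_{\alpha_i}$ and $v_i\in\mathfrak g_{\theta-\alpha_i}$ therefore satisfy (4) for $1\le i,j\le l$.

It remains to check that $l\ge m$. If $\beta$ and $\theta+\beta$ are both roots, then $(\theta+\beta)(h)\ge1$, so $\theta+\beta\in\Psi$. Therefore
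$$[\mathfrak g,e]\subseteq\mathbb Q_ph\oplus\mathbb Q_pe\oplus\bigoplus_{\alpha\in\Psi}\mathfrak g_\alpha,$$
and the right side has dimension $2l+2$. The same computation holds over $\mathbb C$. There it shows that the adjoint orbit of a root vector for $\theta$ has dimension at most $2l+2$. The Killing form identifies adjoint and coadjoint orbits, so $2r\le2l+2$. Thus $l\ge m$, and $e$ is a Heisenberg element.

Let $J$ be the span of all Heisenberg elements. For each root vector $x$, the space $J$ is stable under the unipotent automorphism $\exp(\operatorname{ad}x)$. It is therefore stable under its logarithm $\operatorname{ad}x$. Root vectors generate $\mathfrak g$, so $J$ is an ideal. It contains a non-zero element of every simple ideal, so $J=\mathfrak g$. ∎

## 5. Proof of the Theorem

**Proof of (b).** By Lemma 2, choose a basis $e_1,\dots,e_n$ of $\mathfrak g$ consisting of Heisenberg elements. Rescale it as in Fact 2. By Fact 1 we may assume that $G=\exp L$, where $L=\bigoplus_i\mathbb Z_pe_i$.

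The space $\operatorname{gr}N$ is infinite-dimensional. Otherwise $\mathfrak m^tN=\mathfrak m^{t+1}N$ for some $t$, so $\mathfrak m^tN=0$ by Nakayama's lemma, and $N$ would be finite-dimensional.

On the other hand, $\operatorname{gr}N$ is generated over $k[X_1,\dots,X_n]$ by its finite-dimensional degree-zero part. So for some $i$, no power of $X_i$ kills this part. Put $e=e_i$ and $g=\exp e$. Then
$$(g-1)^t\ \text{ acts non-trivially on }\ N/\mathfrak m^{t+1}N\quad\text{for every }t\ge1,\tag{5}$$
in the sense that it is not the zero operator.

Choose $u_j,v_j$ satisfying (4) for this $e$, and choose an integer $c\ge0$ such that all $p^cu_j$ and $p^cv_j$ lie in $L$. Define elements of $G$ by
$$x_j=\exp(p^cu_j),\qquad y_j=\exp(p^cv_j),\qquad z=\exp(p^{2c}e)=g^{p^{2c}}.$$
By (4) and the Campbell–Hausdorff formula, $x_jy_j=zy_jx_j$ and all other pairs commute. Since $k$ has characteristic $p$, we also have $z-1=(g-1)^{p^{2c}}$ in $kG$.

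For $s\ge1$ put
$$t=p^{2c}(2ms+1)p^s,\qquad V=N/\mathfrak m^{t+1}N.$$
The element $z$ is unipotent on $V$ because $z-1\in\mathfrak m$. By (5), the operator $(z-1)^{(2ms+1)p^s}=(g-1)^t$ is non-zero on $V$. Write $d=d(N)$. Lemma 1 and (1) give
$$p^{(2m+1)s}\le(\dim V)^2=O(t^{2d})=O\big(s^{2d}\,p^{2ds}\big),$$
with implied constants independent of $s$. Letting $s\to\infty$ yields
$$2d\ge2m+1=2r-1.$$
Since $d$ and $r$ are integers, $d\ge r$. ∎

**Proof of (a).** By Fact 1, we may replace $G$ by an open subgroup as in Fact 2. Let $M_0$ be the $R[[G]]$-span of a finite generating set of $M$, and put $k=R/\pi R$ and $N=M_0/\pi M_0$.

If $N$ were finite-dimensional, the compact $R$-module $M_0$ would be finitely generated over $R$ by the topological Nakayama lemma. Then $M$ would be finite-dimensional over $K$, contrary to hypothesis. So (b) applies to $N$, and (2) gives $d(M)=d(N)\ge r$. ∎
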